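\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{repA}{Theorem \ref{BelowDelta}}
\newtheorem*{repB}{Theorem \ref{Everywhere}}
\newtheorem*{repC}{Corollary \ref{UltimateL}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\res}{\restriction}

\begin{document}
\title{The continuum function in HOD and Ultimate \(L\)}
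\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that under \(\AD^+ + V = L(P(\R))\), HOD satisfies \(2^\lambda=\lambda^+\) for every regular cardinal \(\lambda\). This was previously known only in determinacy models whose HOD has been analyzed by fine structure. Our proof uses no fine structure and no smallness assumption.

We prove the same for singular \(\lambda\), except possibly when \(\lambda\) has countable cofinality, all large regular cardinals below \(\lambda\) carry countably complete uniform ultrafilters, and \(\lambda^+\) carries none. In that case we show \(2^\lambda\leq\lambda^{++}\). It follows that the axiom \(V=\text{Ultimate }L\) implies the Generalized Continuum Hypothesis at every regular cardinal, and at every singular cardinal not of this form.
\end{abstract}

\section{Introduction}
\subsection{The axiom \(V=\text{Ultimate }L\)}
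Woodin's axiom \(V=\text{Ultimate }L\) \cite{Woodin} has two clauses. The first is that there is a proper class of Woodin cardinals. The second is that any sentence true in some \(V_\alpha\) is true in a rank initial segment of \(\HOD^{L(A,\R)}\) for some universally Baire set \(A\). The axiom is meant to do for universes with large cardinals what \(V=L\) does for universes without them. Goldberg \cite{Goldberg} tests this program by comparing the combinatorial properties expected of Ultimate \(L\) with those provable of \(V\).

Few of the expected properties have been derived from the axiom itself, and the most basic gap concerns the Generalized Continuum Hypothesis (GCH). Woodin showed that the axiom implies CH \cite{Woodin} and the Ultrapower Axiom (see \cite[Section 2]{GS}). By a theorem of Goldberg \cite{UA}, the Ultrapower Axiom implies the GCH above the least strongly compact cardinal. This paper concerns the cardinals in between.

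\subsection{The GCH in HOD}
The problem reduces to a well-known question about determinacy: \emph{does \(\AD^+ + V=L(P(\R))\) imply that \(\HOD\) satisfies the GCH?} See \cite[Question 3.5]{DIMT} and \cite[Question 2]{Trang}.

Descriptive set theory shows that HOD satisfies CH (see \cite[Section 3]{DIMT}), and Becker \cite{Becker} used it to obtain fragments of the GCH in related models. The full GCH has only been obtained by showing that HOD is a fine structural model. Steel \cite{Steel95} did this for \(L(\R)\). Sargsyan \cite{Hod} reached the minimal model of \(\AD_\R+{}\)``\(\Theta\) is regular,'' and Sargsyan--Trang \cite{LSA} reached the minimal model of the Largest Suslin Axiom. Steel \cite{MousePairs} gave a general analysis assuming Hod Pair Capturing. All of these analyses use mice with short extenders, so they do not apply to the models that would have to witness \(V=\text{Ultimate }L\) in the presence of a supercompact cardinal.

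\subsection{Results}
We answer the question at all cardinals except those of the following kind.

\begin{defn*}[ZFC]
A singular cardinal \(\lambda\) is \emph{exceptional} if \(\cf(\lambda)=\omega\), every sufficiently large regular cardinal below \(\lambda\) carries a countably complete uniform ultrafilter, and \(\lambda^+\) does not.
\end{defn*}

By Ketonen's theorem, if \(\lambda\) is exceptional then some \(\kappa<\lambda\) is \((\omega_1,\rho)\)-strongly compact for all \(\rho\) with \(\kappa\leq\rho<\lambda\). So exceptional cardinals first appear at the level of \({<}\kappa^{+\omega}\)-strong compactness. There are none above a strongly compact cardinal.

\begin{repA}
Assume \(\AD^+ + V=L(P(\R))\). Suppose \(\lambda\) is an infinite cardinal of \(\HOD\) that is less than some Suslin cardinal and is not exceptional in \(\HOD\). Then \(\HOD\vDash 2^\lambda=\lambda^+\).
\end{repA}

Under \(\AD_\R\), every \(\lambda<\Theta\) is less than a Suslin cardinal. In general, two theorems of Woodin extend the conclusion to the remaining cardinals.

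\begin{repB}
Assume \(\AD^+ + V=L(P(\R))\). In \(\HOD\), \(2^\lambda=\lambda^+\) for every infinite cardinal \(\lambda\) that is not exceptional, and in particular for every regular \(\lambda\). If \(\lambda\) is exceptional, \(2^\lambda\leq\lambda^{++}\).
\end{repB}

\begin{repC}
Assume \(V=\textnormal{Ultimate }L\). Then \(2^\lambda=\lambda^+\) for every infinite cardinal \(\lambda\) that is not exceptional, and \(2^\lambda\leq\lambda^{++}\) for every infinite cardinal \(\lambda\).
\end{repC}

These results have two limitations. First, we do not know whether the GCH holds at exceptional cardinals, so we obtain the full GCH only when there are none. Second, the passage from Theorem \ref{BelowDelta} to the other two statements quotes Woodin's theorem that the largest Suslin cardinal is strong up to \(\Theta\) in HOD. That theorem is stated in \cite{GS}, but its proof in full generality is unpublished. It is not used for Theorem \ref{BelowDelta}, or for Theorem \ref{Everywhere} under \(\AD_\R\).

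\subsection{Condensation and covering without mice}
The proof of CH in HOD ranks each ordinal definable real by the first level of the Wadge hierarchy over which it is definable. A basis theorem then shows that each level contributes only countably many reals in the sense of HOD. To run this argument at an uncountable \(\lambda\), we first use the supercompactness of \(\omega_1\) to replace \((\HOD,\lambda)\) by a pair \((W,\eta)\) in which \(\eta\) is countable in \(V\). We then prove two theorems.

The first is a \emph{condensation theorem} (Section \ref{CondensationSection}). It maps any hull of HOD of size \(\eta\) in \(W\) into a level of HOD that has a code in the collapse of \(\eta\) over \(W\). The map is continuous at ordinals of countable cofinality. So each subset of \(\eta\) in \(W\) can be read off, modulo a club, from a set in such a level and a single ordinal \(\nu\) of cofinality \(\eta\).

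The second is a \emph{covering theorem} (Section \ref{CoveringSection}). For each such level, it provides one model with only \(\eta\) subsets of \(\eta\) in which every relevant \(\nu\) has cofinality at most \(\eta\). Hence each level accounts for only \(\eta\) subsets of \(\eta\).

Several ingredients come from earlier work. Section \ref{CodingSection} combines Kunen's analysis of measures with Moschovakis's second periodicity theorem \cite{Moschovakis}, and it is modeled on Woodin's theorem that \(\Sigma^2_1\) has the scale property. Generic codes for ordinals, and the recovery of a countable set of ordinals from a collapsed tree, are ideas of Kechris--Woodin \cite{KW}. The forcing in Section \ref{CondensationSection} is a countable fragment of Vop\v enka's, used in the manner of Gandy--Harrington forcing. Woodin's proof of the Ultrapower Axiom in HOD also embeds hulls of HOD into the HODs of smaller determinacy models, by a different method. The technique of forcing, coding by a real, and appealing to Turing determinacy comes from Steel's proof of CH in \(L[S,x]\) on a cone (see \cite{KoellnerWoodin}). The use of stationary partitions to recover an embedding from its supremum is Solovay's \cite{Solovay}.

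\section{Preliminaries}
We work in \(\mathrm{ZF}+\AD^+ + V=L(P(\R))\), where \(\R=\omega^\omega\). \emph{Through Section \ref{CountingSection} we also assume} DC; this assumption is removed in Section \ref{ConclusionSection}. For background see \cite{Larson, KoellnerWoodin}. If \(S\) is a set of ordinals, \(\HOD_S\) is the inner model of ZFC consisting of the sets hereditarily definable from ordinals and the single parameter \(S\). A \emph{measure} is a countably complete ultrafilter.

\subsection{Suslin sets and reflection}
Let \(\M\) be the union of all transitive sets isomorphic to a structure \((\R/E,F)\) with \(E\) and \(F\) Suslin and co-Suslin. Let \(\delta=\M\cap\Ord\). The following facts are standard. The ordinal \(\delta\) is the supremum of the Suslin cardinals and is a limit of Suslin cardinals. By the Coding Lemma, every bounded subset of \(\delta\) is in \(\M\). Either every set of reals is Suslin and \(\delta=\Theta\), or else \(\delta<\Theta\) is the largest Suslin cardinal and \(V=L(T,\R)\) for a set of ordinals \(T\).

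Our \(\Sigma_1\) formulas may always use \(\R\) as a parameter. Thus an operation is \(\Sigma_1\) if it is computed correctly by every transitive model of a suitable finite fragment of ZF that contains \(\R\) and the arguments.

\begin{thm}[Woodin; {\cite[Theorem 1]{SteelTrang}}]\label{Reflection}
\(\M\prec_{\Sigma_1}V\).\qed
\end{thm}

A \emph{tower} is a sequence \(\langle W_n\rangle_{n<\omega}\) such that for some \(\kappa<\Theta\), each \(W_n\) is a measure on \(\kappa^{n+1}\) and \(W_{n+1}\) projects to \(W_n\). It is \emph{countably complete} if whenever \(A_n\in W_n\) for all \(n\), there is some \(f\in\kappa^\omega\) with \(f\res(n+1)\in A_n\) for all \(n\).

\begin{thm}\label{Measures}
\leavevmode
\begin{enumerate}
\item \textnormal{(Kunen; see \cite{KoellnerWoodin, Larson})} Every countably complete filter on an ordinal below \(\Theta\) extends to a measure, and every measure on such an ordinal is \(\OD\).
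\item \textnormal{(Martin--Steel \cite{MartinSteel})} If \(B\) is Suslin and co-Suslin, there are measures \(W_u\), for nonempty \(u\in\omega^{<\omega}\), such that \(x\in B\) if and only if \(\langle W_{x\res(n+1)}\rangle_{n<\omega}\) is a countably complete tower.
\item \textnormal{(Harrington--Kechris \cite{HK}, Woodin \cite{Unique})} If \(\omega_1\leq\kappa<\delta\), there is a unique normal fine measure \(\mu_\kappa\) on \(P_{\omega_1}(\kappa)\). In particular, \(\mu_\kappa\) is \(\OD\).\qed
\end{enumerate}
\end{thm}

We now stratify HOD. A \emph{Wadge segment} is a set \(\Gamma\subseteq P(\R)\) closed under complements and continuous preimages. A Wadge segment is determined by its height in the Wadge order, so it is OD. Let \(L_\beta(\Gamma)\) be the \(\beta\)-th level of the constructible hierarchy over \(V_{\omega+1}\cup\Gamma\).

\begin{defn}
\(\D_\theta\) is the set of all \(u\) such that for some \(\beta<\theta\) and some Wadge segment \(\Gamma\) of height less than \(\theta\), every element of the transitive closure of \(\{u\}\) is in \(L_\beta(\Gamma)\) and is definable there from ordinals.
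\end{defn}

The sets \(\D_\theta\) are transitive and increase with \(\theta\). Since \(V=L(P(\R))\), their union is HOD. The relation \(u\in\D_\theta\) is \(\Sigma_1\), so by Theorem \ref{Reflection},
\[\HOD\cap\M\subseteq\bigcup_{\theta<\delta}\D_\theta.\]
Each \(\D_\theta\) has a canonical wellorder, which yields a set of ordinals \(K_\theta\) coding \((\D_\theta,\in)\). For \(\theta<\Theta\), the function \(\theta\mapsto K_\theta\) is \(\Sigma_1\). Indeed, it is computed correctly in any transitive model of enough of ZF that contains \(\R\) and a set of Wadge rank greater than \(\theta\).

\subsection{Category}
Let \(\mathbb P\) be a countable partial order. The descending \(\omega\)-sequences in \(\mathbb P\) form a Polish space, and each of them generates a filter. A property \(\psi\) holds for \emph{almost all} \(G\subseteq\mathbb P\) if it holds of the filters generated by a comeager set of sequences. We write \(p\Vdash^*\psi\) if \(\psi\) holds of the filters generated by comeager many sequences below \(p\).

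\begin{lma}\label{Category}
Let \(\mathbb P\) be a countable partial order.
\begin{enumerate}
\item Given a wellordered family of properties, for almost all \(G\), each property \(\psi\) in the family holds of \(G\) if and only if \(p\Vdash^*\psi\) for some \(p\in G\).
\item If \(\mathbb P\in\HOD_S\), then for almost all \(G\), the filter \(G\) is \(\HOD_S\)-generic and every set of ordinals that is \(\OD\) from \(S\) and \(G\) belongs to \(\HOD_S[G]\).
\end{enumerate}
\begin{proof}
For a single property, (1) follows from the Baire property. The general case follows because under AD a wellordered union of meager sets is meager.

For (2), genericity is clear since \(P(\mathbb P)\cap\HOD_S\) is countable. Apply (1) to all properties that are OD from \(S\). A set of the form \(\{\xi:\psi(\xi,G)\}\) is then computed from \(G\) and the set \(\{(p,\xi):p\Vdash^*\psi(\xi,\cdot)\}\), which is in \(\HOD_S\).
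\end{proof}
\end{lma}

\subsection{Making a cardinal countable}
Work for a moment in ZFC. Call \(c:\eta\to\nu\) \emph{\(\omega\)-normal} if it is increasing, cofinal, and continuous at ordinals of cofinality \(\omega\). Such maps are closed under composition. If \(\cf(\eta)>\omega\), they send stationary sets of ordinals of cofinality \(\omega\) to stationary sets. If \(\eta\) is regular and uncountable, any two \(\omega\)-normal maps from \(\eta\) to \(\nu\) agree at all points of cofinality \(\omega\) in some club.

For a countable set of ordinals \(X\), let \(\pi_X:\ot(X)\to X\) be the increasing enumeration.

\begin{lma}\label{Traces}
Suppose \(\omega_1\leq\kappa<\delta\) and \(S\) is a set of ordinals. Let \(N=\HOD_S\), let \(N_X=\HOD_{S,X}\), and let \(N^*\) be the transitive collapse of \(\prod_X N_X/\mu_\kappa\). Then \L o\'s's Theorem holds for this ultraproduct, \(N^*\subseteq N\), and every \(A\in P(\kappa)\cap N\) is represented by \(X\mapsto\pi_X^{-1}[A]\). Moreover, for \(\mu_\kappa\)-almost all \(X\):
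\begin{enumerate}
\item \(\omega_1^{N_X}=\omega_1^N\).
\item \(\pi_X\) is continuous at all ordinals of cofinality \(\omega\) in \(N_X\).
\item Every subset of \(\ot(X)\) in \(N_X\) is \(\pi_X^{-1}[A]\) for some \(A\in P(\kappa)\cap N\).
\end{enumerate}
\begin{proof}
The ultraproduct is wellfounded by DC. \L o\'s's Theorem holds since the models \(N_X\) are uniformly wellordered. Since \(\mu_\kappa\) is OD, the transitive class \(N^*\) and its wellorder are OD from \(S\). Therefore \(N^*\subseteq N\).

For \(A\in N\), let \(j(A)\in N^*\) be represented by the constant function with value \(A\). By normality and fineness, \(X\mapsto\pi_X\) represents \(j\res\kappa\). So if \(A\subseteq\kappa\), then \(X\mapsto\pi_X^{-1}[A]\) represents \((j\res\kappa)^{-1}[j(A)]=A\). Thus \(N\) and \(N^*\) have the same subsets of \(\kappa\). By countable completeness, \(j\) fixes \(\omega_1^N\) and is continuous at ordinals of cofinality \(\omega\). Now (1)--(3) follow from \L o\'s's Theorem.
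\end{proof}
\end{lma}

In particular, a statement about cofinalities or stationary sets up to \(\kappa\) that holds in \(N\) also holds in \(N^*\). It therefore holds of the corresponding preimages in almost every \(N_X\).

\section{Coding by measures}\label{CodingSection}
A Suslin set need not have an ordinal definable Suslin representation, even relative to a real. We get around this by coding the elements of \(\M\) by sequences of measures. All \(\Sigma_1\) facts about such codes turn out to be certified by trees in HOD.

\subsection{Ordinal definable trees}
Using Theorem \ref{Measures}(1), fix an OD enumeration \(\langle U_\xi\rangle_{\xi<\gamma}\) of all measures on the sets \(\kappa^{n+1}\), for \(\kappa<\Theta\) and \(n<\omega\). A subset of a finite product of copies of \(\gamma^\omega\) and \(\R\) is \emph{\(\OD\)-Suslin} if it is the projection \(p[T]\) of an OD tree \(T\) on ordinals. Such a tree belongs to HOD. The OD-Suslin sets include the lightface analytic sets, and they are closed under finite unions, finite intersections, and projections.

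\begin{lma}\label{Periodicity}
If \(\mathcal A\) is \(\OD\)-Suslin, so is \(\mathcal B=\{s:\forall y\in\R\ (s,y)\in\mathcal A\}\).
\begin{proof}
We check that the proof of the second periodicity theorem tolerates the parameter \(s\). Let \(\mathcal A=p[T]\), and let \(\ell(s,y)\) be the leftmost branch of \(T\) over \((s,y)\). For \(u\in\omega^n\) and \(s,s'\in\mathcal B\), consider the game on \(\omega\) in which I produces \(y\), II produces \(y'\), and II wins if
\[\ell(s,u^\frown y)\res n\leq_{\mathrm{lex}}\ell(s',u^\frown y')\res n.\]
Set \(s\leq_u s'\) if II has a winning strategy. Copying and composing strategies shows that \(\leq_u\) is reflexive and transitive. There is no sequence with \(s_k\not\leq_u s_{k+1}\) for all \(k\), since composing winning strategies for I would give an infinite lexicographic descent. Thus \(\leq_u\) is a prewellorder. Let \(\psi_u\) be its rank function.

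Enumerate \(\omega^{<\omega}\) recursively as \(\langle u_i\rangle_{i<\omega}\), and consider the OD tree
\[T'=\{(s\res k,\langle\psi_{u_i}(s)\rangle_{i<k}):s\in\mathcal B,\ k<\omega\}.\]
Clearly \(\mathcal B\subseteq p[T']\). Conversely, suppose \(s\in p[T']\) and \(y\in\R\). There are \(s_n\in\mathcal B\) converging to \(s\) such that \(s_{n+1}\leq_{y\res n}s_n\) for all \(n\). Composing winning strategies for II, with \(y(n)\) as I's first move in the \(n\)-th game, we obtain reals \(y_n\supseteq y\res n\) such that
\[\ell(s_{n+1},y_{n+1})\res n\leq_{\mathrm{lex}}\ell(s_n,y_n)\res n.\]
The branches \(\ell(s_n,y_n)\) therefore converge, and their limit witnesses \((s,y)\in\mathcal A\).
\end{proof}
\end{lma}

Let \(\mathcal W\) be the set of \(m\in\gamma^\omega\) such that \(\langle U_{m(n)}\rangle_{n<\omega}\) is a countably complete tower.

\begin{lma}\label{Towers}
Both \(\mathcal W\) and its complement are \(\OD\)-Suslin.
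\begin{proof}
Failure to be a tower is witnessed by a finite initial segment. A tower fails to be countably complete if and only if there are ordinals \(\alpha_n\) with \(\alpha_{n+1}<i_n(\alpha_n)\) for all \(n\), where \(i_n\) is the natural map from the \(n\)-th ultrapower of the ordinals to the next. So the Martin--Solovay tree of attempts to find such ordinals shows that the complement is OD-Suslin.

For \(\mathcal W\) itself we use the ultrapower of the ordinals by the Martin measure on the Turing degrees. Say that \(\langle[f_k]\rangle_{k\leq n}\) \emph{realizes} a measure \(U\) if for every \(A\in U\), we have \(\langle f_k(d)\rangle_{k\leq n}\in A\) on a cone of \(d\). This relation is OD. It therefore suffices to show that a tower \(\langle W_n\rangle_{n<\omega}\) on \(\kappa\) is countably complete if and only if there is a sequence of ordinals whose initial segments realize the measures \(W_n\).

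If there is such a sequence, countable completeness follows by intersecting cones. Conversely, assume the tower is countably complete, and fix a surjection \(\rho:\R\to P(\kappa^{<\omega})\) by the Coding Lemma. For a degree \(d\), let
\[A_n^d=\kappa^{n+1}\cap\bigcap\{\rho(x):x\leq_T d\text{ and }\rho(x)\in W_n\}.\]
Then \(A^d_n\in W_n\). Let \(\langle f_k(d)\rangle_{k<\omega}\) be the leftmost sequence whose initial segments lie in the sets \(A_n^d\). Then \(\langle[f_k]\rangle_{k<\omega}\) is as required.
\end{proof}
\end{lma}

For \(m\in\gamma^\omega\), let
\[B_m=\{x\in\R:m\circ x\in\mathcal W\}.\]
By Lemma \ref{Towers}, the relation \(x\in B_m\) and its negation are OD-Suslin, and in particular \(B_m\in\M\). By Theorem \ref{Measures}(2), any finitely many Suslin, co-Suslin sets are continuous preimages of a single \(B_m\).

\begin{thm}\label{ODSuslin}
For every \(\Sigma_1\) formula \(\varphi\), the set of \((m_1,\dots,m_k,z)\) such that \(\varphi(B_{m_1},\dots,B_{m_k},z)\) holds is \(\OD\)-Suslin.
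\begin{proof}
By Lemma \ref{Periodicity} and induction on formulas, the conclusion holds for all formulas of second-order arithmetic with predicates for the sets \(B_{m_i}\).

By Theorem \ref{Reflection}, \(\varphi\) holds if and only if it holds in some transitive \(P\in\M\) containing \(\R\) and the sets \(B_{m_i}\). Equivalently, there is some \(m\in\gamma^\omega\) with the following property: \(B_m\) has continuous preimages \(E\) and \(F\) such that \((\R/E,F)\) is wellfounded and extensional, and its transitive collapse contains \(\R\) and the sets \(B_{m_i}\) and satisfies \(\varphi(B_{m_1},\dots,B_{m_k},z)\). This property is expressible in second-order arithmetic with predicates for \(B_m\) and the sets \(B_{m_i}\). The theorem follows by projecting along \(m\).
\end{proof}
\end{thm}

Let \(\Z=\gamma^\omega\times\R\). A point \(s=(m,z)\in\Z\) is a \emph{code} if \(z\) describes a real \(x\) and a continuous function \(f:\R^2\to\R\) such that the relation \(f^{-1}[B_m]\) is wellfounded. In that case \(\|s\|\) denotes the value at \(x\) of the Mostowski collapsing function of this relation. The sets of the form \(\|s\|\) are exactly the elements of \(\M\). By Theorem \ref{ODSuslin}, for each \(\Sigma_1\) formula \(\varphi\) there is an OD tree \(T_\varphi\) such that
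\[p[T_\varphi]=\{(s_1,\dots,s_n):\text{each }s_i\text{ is a code and }\varphi(\|s_1\|,\dots,\|s_n\|)\}.\]
We take the least such tree, so that the sequence \(\langle T_\varphi\rangle_\varphi\) is OD.

\subsection{Generic codes}\label{GenericSection}
For the rest of this section, and in Sections \ref{CondensationSection} and \ref{SmallSection}, fix a set of ordinals \(X\) and let \(W=\HOD_X\). Fix also an infinite cardinal \(\eta\) of \(W\) that is countable in \(V\). The letter \(g\) ranges over filters on \(\Col(\omega,\eta)=\eta^{<\omega}\), and all names are \(\Col(\omega,\eta)\)-names in \(W\).

\begin{defn}
A set \(u\) is \emph{generically coded} if there is a name \(\dot s\) such that for almost all \(g\), \(\dot s^g\) is a code and \(\|\dot s^g\|=u\).
\end{defn}

\begin{lma}\label{Basis}
Suppose \(\varphi\) is \(\Sigma_1\), and \(\dot m_1,\dots,\dot m_k,\dot z\) are names such that for almost all \(g\), some \(v\) satisfies \(\varphi(B_{\dot m_1^g},\dots,B_{\dot m_k^g},\dot z^g,v)\). Then there is a name \(\dot t\) such that for almost all \(g\), \(\dot t^g\) is a code for such a \(v\).
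\begin{proof}
By Theorem \ref{Reflection}, \(v\) can be found in \(\M\), so it has a code. By Theorem \ref{ODSuslin}, the relation ``\(t\) is a code for such a \(v\)'' is the projection of a tree \(T\in\HOD\subseteq W\). By the absoluteness of wellfoundedness, for almost all \(g\) there is a suitable \(t\) in \(W[g]\). The existence of the corresponding branch of \(T\) is therefore forced, and the maximal principle in \(W\) gives \(\dot t\).
\end{proof}
\end{lma}

\begin{lma}\label{Closure}
\leavevmode
\begin{enumerate}
\item The ordinal \(\eta\) is generically coded, and the generically coded sets are closed under \(\Sigma_1\) functions.
\item If \(u\in W\) is a generically coded subset of \(P(\eta)\), then \(|u|^W\leq\eta\).
\item Suppose \(u\) is generically coded, \(\varphi\) is \(\Sigma_1\), and some set of ordinals \(v\) satisfies \(\varphi(u,v)\). Then there is a generically coded set \(Z\subseteq\eta^{<\omega}\times\Ord\) in \(W\) such that \(\varphi(u,Z^g)\) holds for almost all \(g\), where \(Z^g=\{\xi:\exists p\in g\ (p,\xi)\in Z\}\).
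\end{enumerate}
\begin{proof}
(1) This is immediate from Lemma \ref{Basis}, since \(W[g]\) contains a wellorder of \(\omega\) of type \(\eta\).

(2) The set \(u\) is countable in \(V\), being a wellorderable family of subsets of a countable set. Take a \(W\)-generic \(g\) such that \(W[g]\) contains a code \(s\) for \(u\), and let \(z\in W[g]\) be a wellorder of \(\omega\) of type \(\eta\). Some real \(w\) enumerates the subsets of \(\omega\) that correspond under \(z\) to elements of \(\|s\|\). This relation between \(s\), \(z\), and \(w\) is OD-Suslin, so there is such a \(w\) in \(W[g]\). Thus \(u\) is countable in \(W[g]\).

(3) By Lemma \ref{Basis}, there is a name \(\dot t=(\dot m,\dot z)\) such that for almost all \(g\), \(\|\dot t^g\|\) is a set of ordinals \(v\) satisfying \(\varphi(u,v)\). Let
\[Z=\{(p,\xi):p\Vdash^*\xi\in\|\dot t^g\|\}.\]
This set is OD from \(X\), so it is in \(W\). By Lemma \ref{Category}(1), \(Z^g=\|\dot t^g\|\) for almost all \(g\).

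It remains to show that \(Z\) is generically coded. In \(W\), let \(e:\eta\to\gamma\) list every ordinal that some condition forces to be a value of \(\dot m\). Let
\[\tau=\{(p,n,\alpha,k):p\Vdash\dot m(n)=e(\alpha)\text{ and }\dot z(n)=k\}.\]
Given a generic \(g\), viewed as a surjection from \(\omega\) onto \(\eta\), let \(m^*=e\circ g\) and let \(z^*\in W[g]\) be a real coding \(g\) and \(\tau\). For almost any filter \(h\), we have \(\dot t^h=(m^*\circ x,z)\), where the reals \(x\) and \(z\) are computed from \(h\) and \(z^*\). Moreover
\[B_{m^*\circ x}=\{y:x\circ y\in B_{m^*}\}.\]
So any transitive model of enough of ZF that contains \(\R\) and \(B_{m^*}\) computes \(h\mapsto\|\dot t^h\|\) from \(z^*\) for almost all \(h\), and hence computes \(Z\). Thus \(Z\) is the value of a fixed \(\Sigma_1\) function at \((B_{m^*},z^*)\), and Lemma \ref{Basis} applies.
\end{proof}
\end{lma}

\section{Condensation}\label{CondensationSection}
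A given element of \(\HOD\cap\M\) need not be generically coded. The next theorem replaces it with one that is, and that has all of its \(\Sigma_1\) properties over \(\eta\) many parameters. It is essential that the map making this replacement belongs to \(W\), not merely to \(W[g]\).

\begin{thm}\label{Condensation}
Suppose \(e:\eta\to\delta\) is in \(W\) and \(a\in\HOD\cap\M\). There are a set \(Y\subseteq\HOD\cap\M\) and a function \(\sigma:Y\to\HOD\cap\M\) in \(W\) with the following properties:
\begin{enumerate}
\item \(Y\) contains \(a\), the values of \(e\), and every element of \(\HOD\) that is \(\Sigma_1\)-definable from elements of \(Y\).
\item If \(\varphi\) is \(\Sigma_1\) and \(u_1,\dots,u_n\in Y\) satisfy \(\varphi\), then so do \(\sigma(u_1),\dots,\sigma(u_n)\).
\item Every value of \(\sigma\) is generically coded.
\item If \(\alpha\in Y\) is an ordinal of cofinality \(\omega\) in \(V\), then \(\sigma(\alpha)=\sup\sigma[Y\cap\alpha]\).
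\end{enumerate}
\begin{proof}
Fix a limit ordinal \(\chi\) such that \(V_\chi\) contains \(\M\), \(\langle U_\xi\rangle_{\xi<\gamma}\), and \(\langle T_\varphi\rangle_\varphi\). Let \(\mathcal Y\) be the collection of elements of \(V_\chi\) definable there from these three objects, \(a\), and finitely many values of \(e\). Then \(\mathcal Y\) is a countable collection of OD sets, and it has an enumeration of length \(\eta\) that is OD from \(X\). Let \(Y=\mathcal Y\cap\HOD\cap\M\). Then (1) holds by Theorem \ref{Reflection}.

Let \(\mathbb P_n\) consist of the nonempty subsets of \(\Z^n\) that belong to \(\mathcal Y\), ordered by inclusion. For each \(k\), the conditions on which \(\vec s\res k\) is constant are dense: one can restrict any condition to the points where \(\vec s\res k\) takes its least value. So almost every \(G\subseteq\mathbb P_n\) determines a point \(\vec s_G\in\Z^n\). This point need not belong to the conditions in \(G\). We do, however, have two facts.

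\medskip
\noindent\emph{Fact A. If \(q\in\mathbb P_n\) and \(q\subseteq p[T_\varphi]\), then \(q\Vdash^*\vec s_G\in p[T_\varphi]\).}

Let \(\ell(\vec s)\) be the leftmost branch of \(T_\varphi\) over \(\vec s\). Since \(T_\varphi\in\mathcal Y\), the conditions on which \(\vec s\res k\) and \(\ell(\vec s)\res k\) are both constant are dense below \(q\). A filter meeting all of these dense sets determines a branch of \(T_\varphi\) over \(\vec s_G\).

\medskip
\noindent\emph{Fact B. Let \(\mathrm{pr}:\Z^n\to\Z^k\) be a coordinate projection, and let \(q\in\mathbb P_n\). For any property \(\psi\), if \(\mathrm{pr}[q]\Vdash^*\psi(\vec s_G)\), then \(q\Vdash^*\psi(\mathrm{pr}(\vec s_G))\).}

The projection maps descending sequences below \(q\) continuously to descending sequences below \(\mathrm{pr}[q]\), and it commutes with the formation of \(\vec s_G\). This map is open, because if \(r'\leq\mathrm{pr}[r]\), then \(r\cap\mathrm{pr}^{-1}[r']\) is a condition whose projection is \(r'\). Hence preimages of comeager sets are comeager.

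\medskip
Fix \(u\in Y\), and let \(q_u\in\mathbb P_1\) be the set of all codes for \(u\). Membership in HOD is \(\Sigma_1\), so by Fact A, \(q_u\Vdash^*\) ``\(s_G\) is a code for an element of HOD.'' Since \(\HOD\cap\M\) is wellordered, Lemma \ref{Category}(1) shows that the conditions \(q\) such that \(q\Vdash^*\|s_G\|=v\) for some \(v\) are dense below \(q_u\).

Suppose \(q,q'\leq q_u\) are two such conditions, with values \(v\) and \(v'\). Every \((s,s')\in q\times q'\) satisfies \(\|s\|=\|s'\|\). By Fact A, so does the pair determined by almost any filter below \(q\times q'\). By Fact B, the coordinates of that pair code \(v\) and \(v'\). Therefore \(v=v'\). So there is a unique set \(\sigma(u)\) such that
\[q_u\Vdash^*\|s_G\|=\sigma(u).\]
The function \(\sigma\) is OD from \(X\) and is contained in HOD, so \(\sigma\in W\).

For (2), apply Facts A and B to the condition \(q_{u_1}\times\dots\times q_{u_n}\subseteq p[T_\varphi]\).

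For (3), let \(\langle r_\alpha\rangle_{\alpha<\eta}\) be an enumeration of \(\mathbb P_1\) that is OD from \(X\). Given \(g\in\eta^\omega\), form a descending sequence below \(q_u\) as follows. At step \(n\), pass to \(r_{g(n)}\) if it extends the current condition, and otherwise repeat the current condition. This is a continuous open map, so for almost all \(g\) the resulting point \(s_G\) codes \(\sigma(u)\). The relation stating that an initial segment of \(g\) determines a given initial segment of \(s_G\) is OD from \(X\). It therefore yields a name in \(W\).

For (4), let \(\beta=\sup\sigma[Y\cap\alpha]\). By (2), \(\beta\leq\sigma(\alpha)\). Suppose towards a contradiction that \(\beta<\sigma(\alpha)\). Let \(q\) be the set of pairs of codes \((s,t)\) such that \(\|s\|=\alpha\) and \(\|t\|\) is a cofinal function from \(\omega\) to \(\alpha\). This set is nonempty, so \(q\in\mathbb P_2\). By Facts A and B, \(q\Vdash^*\) ``\(\|t_G\|\) is a cofinal function from \(\omega\) to \(\sigma(\alpha)\).'' So there are \(r\leq q\) and \(k<\omega\) such that
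\[r\Vdash^*\|t_G\|(k)>\beta.\]
Shrinking \(r\), we may assume that \(\|t\|(k)\) has a constant value \(\xi\) for \((s,t)\in r\). Then \(\xi\in Y\cap\alpha\). Every \((s,t,t')\in r\times q_\xi\) satisfies \(\|t\|(k)=\|t'\|\). Applying Facts A and B to \(r\times q_\xi\) gives \(\sigma(\xi)>\beta\), a contradiction.
\end{proof}
\end{thm}

\section{Covering}\label{CoveringSection}
\subsection{Destroying stationary partitions uniformly}
An ordinal of countable cofinality can carry a stationary partition in an inner model, and one can destroy the partition by adding a cofinal \(\omega\)-sequence to that model. Under AD one cannot choose such sequences for all countable limit ordinals at once. The next theorem says that one can nevertheless destroy a wellordered family of partitions all at once.

\begin{thm}\label{Uniform}
Let \(\theta<\delta\). Suppose \(\langle\nu_i,E_i^n:i<\iota,\ n<\omega\rangle\) is such that for each \(i\), the ordinal \(\nu_i\leq\theta\) has cofinality \(\omega\), and the sets \(E_i^n\) are pairwise disjoint sets of ordinals of cofinality \(\omega\) in \(\HOD\). Then there is a sequence \(\langle D_i\rangle_{i<\iota}\) such that for each \(i\), the set \(D_i\) is cofinal in \(\nu_i\), and for some \(n\), no limit point of \(D_i\) below \(\nu_i\) belongs to \(E_i^n\).
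\begin{proof}
Fix a Suslin cardinal \(\kappa\) with \(\max(\theta,\omega_1)<\kappa<\delta\). Fix a tree \(T\) on \(\omega\times\kappa\) whose projection is not \(\kappa'\)-Suslin for any \(\kappa'<\kappa\). For \(z\in p[T]\), let \(\ell(z)\in\kappa^\omega\) be the leftmost branch over \(z\). By the choice of \(T\), there are \(\kappa\) many sequences of the form \(\ell(z)\res n\). Enumerate them without repetition as \(\langle t_\xi\rangle_{\xi<\kappa}\). Let \(S\) be a set of ordinals coding \(T\), this enumeration, and the given family.

Call \(X\in P_{\omega_1}(\kappa)\) \emph{honest} if for each \(\xi\in X\), there is some \(z\) with \(t_\xi\subseteq\ell(z)\in X^\omega\). By fineness, countable completeness, and normality, \(\mu_\kappa\)-almost every \(X\) is honest. For honest \(X\), let \(T_X\) be the preimage of \(T\) under \(\pi_X\), and let \(t^X_\alpha=\pi_X^{-1}\circ t_{\pi_X(\alpha)}\).

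\medskip
\noindent\emph{Claim. If \(X\) is honest, then \(\pi_X\) is \(\OD\) from \(S\), \(T_X\), and \(\langle t^X_\alpha\rangle_{\alpha<\ot(X)}\).}

Fix \(\alpha\), let \(\xi=\pi_X(\alpha)\), and let \(n\) be the length of \(t_\alpha^X\). Consider the reals \(z\) over which \(T_X\) has a branch extending \(t^X_\alpha\). For each of them, \(\ell(z)\res n\leq_{\mathrm{lex}}t_\xi\). By honesty, equality holds for at least one. This defines \(t_\xi\), and hence \(\xi\), which proves the claim.

\medskip
For a real \(x\), call \(i\) \emph{\(x\)-bad} if \(\nu_i\) has uncountable cofinality in \(\HOD_{S,x}\) and the set
\[y_i(x)=\{n<\omega:E_i^n\cap\nu_i\text{ is stationary in }\nu_i\text{ in }\HOD_{S,x}\}\]
is infinite. If \(x\leq_T x'\), then every \(x'\)-bad index is \(x\)-bad. It suffices to find a real \(x\) with no bad index. For then, working in \(\HOD_{S,x}\), we can choose each \(D_i\) to be either a cofinal set of order type \(\omega\) or a club disjoint from some \(E_i^n\).

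Suppose instead that every \(x\) has a bad index. Let \(i(x)\) be the least one, and let \(y(x)=y_{i(x)}(x)\). The real \(y(x)\) depends only on the Turing degree of \(x\). By Turing determinacy, it has a constant value \(y\) on the cone above some real \(x\). Fix this \(x\), and write \(i=i(x)\), \(\nu=\nu_i\), \(E^n=E_i^n\cap\nu\), and \(n_0=\min y\). We will find \(x'\geq_T x\) with \(n_0\notin y(x')\).

Apply Lemma \ref{Traces} to \(N=\HOD_{S,x}\). We obtain an honest \(X\) such that the following hold in \(N_X=\HOD_{S,x,X}\):
\begin{itemize}
\item \(\omega_1=\omega_1^N\), and \(\bar\nu=\ot(X\cap\nu)\) has uncountable cofinality.
\item For \(n\in y\), the set \(\pi_X^{-1}[E^n]\) is stationary in \(\bar\nu\) and consists of ordinals of cofinality \(\omega\).
\item The map \(\pi_X\res\bar\nu:\bar\nu\to\nu\) is \(\omega\)-normal.
\end{itemize}
The last item uses that \(\nu\) has cofinality \(\omega\) in \(V\), so that almost every \(X\) is cofinal in \(\nu\). It follows that in \(N_X\), the ordinal \(\nu\) has uncountable cofinality and \(E^n\) is stationary for all \(n\in y\).

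Force over \(N_X\) in three steps.

First collapse \(\ot(X)\) to \(\omega_1\) with countable conditions. This preserves the stationarity of the sets \(E^n\) for \(n\in y\). In the extension, fix an increasing cofinal \(\bar c:\omega_1\to\bar\nu\), and let \(c:\omega_1\to\nu\) enumerate the closure in \(\nu\) of the range of \(\pi_X\circ\bar c\).

Second, shoot a club \(D\) through \(\omega_1\setminus c^{-1}[E^{n_0}]\) with countable closed conditions. This preserves \(\omega_1\) and the stationarity of \(c^{-1}[E^n]\) for all \(n\in y\setminus\{n_0\}\).

Third, let \(A\subseteq\omega_1\) code \(T_X\), \(\langle t_\alpha^X\rangle_{\alpha<\ot(X)}\), \(\bar c\), and \(D\). Code \(A\) by a real \(w\) using almost disjoint forcing, relative to an almost disjoint sequence of length \(\omega_1\) that belongs to \(N\). This forcing is ccc.

Since \(\omega_1^V\) is inaccessible in \(N_X\), the iteration is countable in \(V\). Choose a generic filter \(G\in V\) as in Lemma \ref{Category}(2), and let \(x'=x\oplus w\). Every set of ordinals in \(\HOD_{S,x'}\) then belongs to \(N_X[G]\). So in \(\HOD_{S,x'}\), the ordinal \(\nu\) has uncountable cofinality and \(E^n\) is stationary for \(n\in y\setminus\{n_0\}\). Hence \(i\) is \(x'\)-bad, and therefore \(i(x')=i\).

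On the other hand, \(A\in\HOD_{S,x'}\). By the claim, \(\pi_X\in\HOD_{S,x'}\), and so this model contains the club \(c[D]\), which is disjoint from \(E^{n_0}\). Thus \(n_0\notin y(x')\), contradicting \(y(x')=y\).
\end{proof}
\end{thm}

\subsection{A small covering model}\label{SmallSection}
We return to the model \(W\) and the cardinal \(\eta\) of Section \ref{GenericSection}.

\begin{defn}
A \emph{\(\theta\)-partition} is a sequence \(\langle E^n\rangle_{n<\omega}\in\D_\theta\) of pairwise disjoint sets of limit ordinals, such that each of these ordinals has a cofinal \(\omega\)-sequence in \(\D_\theta\). An ordinal \(\nu<\theta\) is \emph{\(\theta\)-split} if \(\omega<\cf^W(\nu)\leq\eta\) and there is a \(\theta\)-partition such that in \(W\), every \(E^n\cap\nu\) is stationary in \(\nu\).
\end{defn}

Below, \(\mathrm{ZFC}^-\) is ZFC without the Power Set Axiom, formulated with Collection and the wellordering principle.

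\begin{thm}\label{Covering}
Suppose the ordinal \(\theta\) is generically coded. Then there is a transitive model \(C\in W\) of \(\mathrm{ZFC}^-\), containing \(\eta\), \(\theta\), and \(\D_\theta\), with the following properties:
\begin{enumerate}
\item \(|P(\eta)\cap C|^W\leq\eta\).
\item Every \(\theta\)-split ordinal has cofinality at most \(\eta\) in \(C\).
\end{enumerate}
\begin{proof}
Consider all pairs \((\nu,\vec E)\) such that \(\nu<\theta\) has cofinality \(\omega\) in \(V\) and \(\vec E\) is a \(\theta\)-partition, in their canonical wellorder. Let \(\varphi(\theta,v)\) state that \(v\) is a set of ordinals coding a sequence that satisfies the conclusion of Theorem \ref{Uniform} for this family. This statement is \(\Sigma_1\). Indeed, it can be verified in any model as in the computation of \(K_\theta\) that also contains a surjection from \(\R\) onto \(\theta\), since such a model contains every countable subset of \(\theta\).

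By Theorem \ref{Uniform}, some \(v\) satisfies \(\varphi(\theta,v)\). Let \(Z\in W\) be given by Lemma \ref{Closure}(3). Let \(C\) be the least level of \(L[K_\theta,Z]\) that satisfies \(\mathrm{ZFC}^-\) and has \(K_\theta\), \(Z\), \(\eta\), and \(\theta\) as elements. Then \(\D_\theta\in C\in W\). The set \(P(\eta)\cap C\) is obtained from \(\theta\), \(\eta\), and \(Z\) by a \(\Sigma_1\) function. So (1) follows from Lemma \ref{Closure}(1) and (2).

For (2), suppose \(\vec E\) witnesses that \(\nu\) is \(\theta\)-split. Since \(\eta\) is countable, \(\nu\) has cofinality \(\omega\) in \(V\). Take a \(W\)-generic \(g\) such that \(\varphi(\theta,Z^g)\) holds. Then \(C[g]\) contains a cofinal set \(D\subseteq\nu\) whose limit points below \(\nu\) avoid some \(E^n\).

Assume towards a contradiction that \(\cf^C(\nu)>\eta\). Since the forcing has size \(\eta\), the ordinal \(\nu\) has uncountable cofinality in \(C[g]\), and every club subset of \(\nu\) in \(C[g]\) contains a club in \(C\). Applying this to the limit points of \(D\), we obtain a club in \(C\subseteq W\) that is disjoint from \(E^n\). This contradicts the stationarity of \(E^n\cap\nu\) in \(W\).
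\end{proof}
\end{thm}

\section{The continuum function}
\subsection{Counting subsets}\label{CountingSection}
\begin{thm}\label{Counting}
Suppose \(\lambda<\delta\) and one of the following holds:
\begin{enumerate}
\item[\textnormal{(a)}] \(\lambda\) is an infinite regular cardinal of \(\HOD\).
\item[\textnormal{(b)}] \(\lambda\) is the supremum of an increasing sequence \(\langle\lambda_k\rangle_{k<\omega}\in\HOD\) of uncountable regular cardinals of \(\HOD\), each of cofinality \(\omega\) in \(V\).
\end{enumerate}
Then \(\HOD\vDash 2^\lambda=\lambda^+\).
\begin{proof}
Since HOD satisfies CH, we may assume \(\lambda>\omega\). To treat the two cases together, let \(r=1\) and \(\lambda_0=\lambda\) in case (a), and let \(r=\omega\) in case (b). Working in HOD, choose for each \(k<r\) a partition \(\langle S^k_\xi\rangle_{\xi<\lambda_k}\) of the ordinals of cofinality \(\omega\) below \(\lambda_k\) into stationary sets. Also choose in HOD a function \(\Lambda\) assigning a cofinal \(\omega\)-sequence to each ordinal of cofinality \(\omega\) below \(\lambda\).

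Apply Lemma \ref{Traces} with \(N=\HOD\) and \(\kappa=\max(\lambda,\omega_1)\). Given \(X\in P_{\omega_1}(\kappa)\), write
\[W=\HOD_X,\quad\eta=\ot(X\cap\lambda),\quad\eta_k=\ot(X\cap\lambda_k),\quad\pi=\pi_X\res\eta.\]
For \(\mu_\kappa\)-almost all \(X\), the following hold in \(W\):
\begin{itemize}
\item Each \(\eta_k\) is an uncountable regular cardinal, and \(\eta=\sup_{k<r}\eta_k\).
\item For \(\xi<\eta_k\), the set \(\bar S^k_\xi=\pi^{-1}[S^k_{\pi(\xi)}]\) is stationary in \(\eta_k\) and consists of ordinals of cofinality \(\omega\).
\item The map \(\pi\) is the identity on \(\omega\) and is continuous at ordinals of cofinality \(\omega\). In case (b), it maps each \(\eta_k\) cofinally into \(\lambda_k\).
\item Every subset of \(\eta\) is \(\pi^{-1}[A]\) for some \(A\in P(\lambda)\cap\HOD^V\).
\end{itemize}
Fix such an \(X\). We will show that \(W\vDash 2^\eta=\eta^+\). This suffices: by \L o\'s's Theorem it implies \(N^*\vDash2^\lambda=\lambda^+\), and \(N^*\) is an inner model of HOD with the same subsets of \(\lambda\).

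Suppose \(\nu\) has cofinality \(\eta_k\) in \(W\) and \(F\in W\) is a set of ordinals. Working in \(W\), choose an \(\omega\)-normal map \(c:\eta_k\to\nu\) and define
\[\dec_k(\nu,F)=\{\xi<\eta_k:c^{-1}[F]\cap\bar S^k_\xi\text{ is stationary}\}.\]
This set does not depend on \(c\). For \(\theta<\delta\), let \(P_\theta\) be the collection of all sets \(\bigcup_{k<r}\dec_k(\nu_k,F_k)\) such that:
\begin{itemize}
\item Each \(\nu_k\) is \(\theta\)-split and has cofinality \(\eta_k\) in \(W\).
\item \(\langle F_k\rangle_{k<r}\in\D_\theta\), and in case (b), \(\langle\nu_k\rangle_{k<r}\in\D_\theta\).
\end{itemize}
The sequence \(\langle P_\theta\rangle_{\theta<\delta}\) is OD from \(X\), so it belongs to \(W\). It is increasing under inclusion.

\medskip
\noindent\emph{Claim 1. If \(\theta\) is generically coded, then \(|P_\theta|^W\leq\eta\).}

Let \(C\) be given by Theorem \ref{Covering}, and let \(\langle\nu_k,F_k\rangle_{k<r}\) be as in the definition of \(P_\theta\). This sequence belongs to \(C\). Working in \(C\), let \(\rho_k=\cf(\nu_k)\leq\eta\), choose increasing continuous cofinal maps \(c_k:\rho_k\to\nu_k\), and let \(F'_k=c_k^{-1}[F_k]\). In \(W\), the ordinal \(\rho_k\) has cofinality \(\eta_k\), and
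\[\dec_k(\nu_k,F_k)=\dec_k(\rho_k,F'_k).\]
So each element of \(P_\theta\) is determined in \(W\) by a sequence \(\langle\rho_k,F'_k\rangle_{k<r}\) that is coded by an element of \(P(\eta)\cap C\). There are at most \(\eta\) of these.

\medskip
\noindent\emph{Claim 2. Every \(\bar A\in P(\eta)\cap W\) belongs to \(P_\theta\) for some generically coded \(\theta\).}

Take \(A\in P(\lambda)\cap\HOD\) with \(\bar A=\pi^{-1}[A]\), and let
\[F_k=\bigcup\{S^k_\xi:\xi\in A\cap\lambda_k\},\qquad\vec E_k=\langle S^k_n\rangle_{n<\omega}.\]
The tuple \(u=(\langle\lambda_k\rangle_{k<r},\langle F_k\rangle_{k<r},\langle\vec E_k\rangle_{k<r},\Lambda)\) is in \(\HOD\cap\M\), so \(u\in\D_{\theta_0}\) for some \(\theta_0<\delta\). Apply Theorem \ref{Condensation} with \(e=\pi\) and \(a=(u,\theta_0)\) to obtain \(\sigma\). Then \(\theta=\sigma(\theta_0)\) is generically coded. Since \(\sigma\) preserves \(\Sigma_1\) formulas, \(\sigma(u)\in\D_\theta\). Hence the sequences \(\langle\sigma(\lambda_k)\rangle_{k<r}\) and \(\langle\sigma(F_k)\rangle_{k<r}\) are in \(\D_\theta\), and each \(\sigma(\vec E_k)\) is a \(\theta\)-partition.

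Let \(b=\sigma\circ\pi\). This is an increasing function in \(W\). If \(\alpha<\eta\) has cofinality \(\omega\) in \(W\), then \(\pi(\alpha)=\sup\pi[\alpha]\), and so Theorem \ref{Condensation}(4) gives \(b(\alpha)=\sup b[\alpha]\). Therefore, setting \(\nu_k=\sup b[\eta_k]\), the map \(b\res\eta_k:\eta_k\to\nu_k\) is \(\omega\)-normal in \(W\).

We have \(\nu_k\leq\sigma(\lambda_k)<\theta\). For \(n<\omega\), the set \(\sigma(S^k_n)\) includes \(b[\bar S^k_n]\), which is stationary in \(\nu_k\) in \(W\). So \(\nu_k\) is \(\theta\)-split. In case (b), the ordinal \(\lambda_k\) has cofinality \(\omega\) in \(V\) and \(\pi[\eta_k]\) is cofinal in it. Theorem \ref{Condensation}(4) then gives \(\nu_k=\sigma(\lambda_k)\), and hence \(\langle\nu_k\rangle_{k<\omega}\in\D_\theta\).

Finally, for \(\xi<\eta_k\) and \(\alpha\in\bar S^k_\xi\),
\[b(\alpha)\in\sigma(F_k)\iff\pi(\alpha)\in F_k\iff\xi\in\bar A.\]
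Thus \(\dec_k(\nu_k,\sigma(F_k))=\bar A\cap\eta_k\) for each \(k\), and so \(\bar A\in P_\theta\).

\medskip
By the two claims, \(W\) satisfies that \(P(\eta)\) is the union of a chain of sets of size at most \(\eta\), namely those \(P_\theta\) that have size at most \(\eta\). Such a union has size at most \(\eta^+\).
\end{proof}
\end{thm}

\subsection{Singular cardinals}\label{ConclusionSection}
From now on we do not assume DC.

\begin{lma}
Theorem \ref{Counting} holds without \(\DC\).
\begin{proof}
If some set of reals is not Suslin, then \(V=L(T,\R)\), and DC follows from \(\DC_\R\). So assume every set of reals is Suslin. By the Coding Lemma, the set \(P(\lambda)\cap\HOD\) belongs to \(\HOD\cap\M\). It is therefore contained in \(\D_\theta\) for some \(\theta\) with \(\lambda<\theta<\Theta\).

Choose \(B\subseteq\R\) such that \(\theta<\delta^{L(B,\R)}\). The model \(L(B,\R)\) satisfies \(\AD^++\DC\) and contains every countable subset of \(\lambda\). It is determined by the Wadge rank of \(B\), so
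\[\D_\theta\subseteq\HOD^{L(B,\R)}\subseteq\HOD.\]
The two HODs thus have the same subsets of \(\lambda\). Hence the hypotheses of Theorem \ref{Counting} pass down to \(L(B,\R)\), and its conclusion passes back up.
\end{proof}
\end{lma}

\begin{thm}\label{BelowDelta}
Assume \(\AD^+ + V=L(P(\R))\). Suppose \(\lambda\) is an infinite cardinal of \(\HOD\) that is less than some Suslin cardinal and is not exceptional in \(\HOD\). Then \(\HOD\vDash 2^\lambda=\lambda^+\).
\begin{proof}
Call a regular cardinal of HOD \emph{measured} if it carries a countably complete uniform ultrafilter in HOD. By Theorem \ref{Measures}(1), applied to the filter of cobounded sets, every regular cardinal of HOD below \(\Theta\) with uncountable cofinality in \(V\) is measured. Theorem \ref{Counting} therefore shows that the following hold in HOD for all infinite cardinals \(\rho<\delta\):
\begin{enumerate}
\item[(i)] If \(\rho\) is regular, then \(2^\rho=\rho^+\).
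\item[(ii)] If \(\rho\) is singular of cofinality \(\omega\) and \(2^\rho>\rho^+\), then all sufficiently large regular cardinals below \(\rho\) are measured.
\end{enumerate}
The rest of the argument takes place in HOD. By (i), every singular cardinal below \(\delta\) is a strong limit.

We first show that any \(\rho\) as in (ii) is exceptional, using Solovay's argument \cite{Solovay}. Suppose not. Then for some \(\kappa<\rho\), every regular cardinal in \([\kappa,\rho^+]\) is measured. By Ketonen's theorem (see \cite[Section 2.3]{Goldberg}), there is a countably complete fine ultrafilter on \(P_\kappa(\rho^+)\). Let \(j\) be its ultrapower embedding. In the ultrapower, \(\zeta=\sup j[\rho^+]\) has cofinality less than \(j(\kappa)\), and so \(\zeta<j(\rho^+)\).

For each \(\alpha<\rho^+\) of cofinality less than \(\kappa\), fix a cofinal set \(c_\alpha\subseteq\alpha\) of size less than \(\kappa\). There are disjoint intervals \(I_\xi\subseteq\rho^+\), for \(\xi<\rho^+\), such that \(j(\vec c)_\zeta\) meets each \(j(I_\xi)\). Let \(d_\alpha=\{\xi:c_\alpha\cap I_\xi\neq\emptyset\}\), so that \(|d_\alpha|<\kappa\). If \(s\subseteq\rho^+\) is countable, then \(j(s)=j[s]\subseteq j(\vec d)_\zeta\), and hence \(s\subseteq d_\alpha\) for some \(\alpha\). Thus \(2^\rho=\rho^\omega\leq\rho^+\cdot\kappa^\omega=\rho^+\), a contradiction.

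It remains to treat singular \(\lambda\) of uncountable cofinality. Suppose \(2^\lambda>\lambda^+\). By Silver's theorem, the set \(E\) of singular \(\rho<\lambda\) of cofinality \(\omega\) with \(2^\rho>\rho^+\) is stationary. By (ii) and Fodor's Lemma, there is some \(\kappa<\lambda\) such that every regular cardinal in \([\kappa,\lambda)\) is measured. Then no \(\rho\in E\) above \(\kappa\) is exceptional, contrary to what we just proved.
\end{proof}
\end{thm}

\subsection{Above the Suslin cardinals}
We quote two theorems of Woodin. For the first see \cite{Larson}. The second is \cite[Theorem 2.6]{GS}.

\begin{thm}[Woodin]\label{Top}
Assume \(\AD^+ + V=L(P(\R))\).
\begin{enumerate}
\item \(\HOD=L[S]\) for some \(S\subseteq\Theta\).
\item If \(\delta\) is the largest Suslin cardinal and \(\rho<\Theta\), then there is a normal measure \(U\) on \(\delta\) such that \(j_U(\delta)>\rho\) and \(j_U(\HOD)\) has the same subsets of \(\rho\) as \(\HOD\).\qed
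\end{enumerate}
\end{thm}

\begin{thm}\label{Everywhere}
Assume \(\AD^+ + V=L(P(\R))\). In \(\HOD\), \(2^\lambda=\lambda^+\) for every infinite cardinal \(\lambda\) that is not exceptional, and in particular for every regular \(\lambda\). If \(\lambda\) is exceptional, \(2^\lambda\leq\lambda^{++}\).
\begin{proof}
Suppose \(\lambda\) is not exceptional. If \(\lambda<\delta\), apply Theorem \ref{BelowDelta}. If \(\lambda\geq\Theta\), apply Theorem \ref{Top}(1) and G\"odel's condensation argument.

Suppose \(\delta\leq\lambda<\Theta\). By the Coding Lemma, \(\rho=(2^{\lambda^+})^{\HOD}\) is less than \(\Theta\). Take \(U\) as in Theorem \ref{Top}(2). Then HOD and \(j_U(\HOD)\) agree on whether \(\lambda\) is exceptional and on whether \(2^\lambda=\lambda^+\). The map \(j_U\res\HOD\) is elementary and \(\lambda<j_U(\delta)\). So Theorem \ref{BelowDelta} implies that \(2^\lambda=\lambda^+\) holds in \(j_U(\HOD)\), and hence in HOD.

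The last assertion follows from \(2^\lambda\leq 2^{\lambda^+}=\lambda^{++}\).
\end{proof}
\end{thm}

\begin{cor}\label{UltimateL}
Assume \(V=\textnormal{Ultimate }L\). Then \(2^\lambda=\lambda^+\) for every infinite cardinal \(\lambda\) that is not exceptional, and \(2^\lambda\leq\lambda^{++}\) for every infinite cardinal \(\lambda\).
\begin{proof}
Here we work in ZFC. Let \(\varphi\) say that every set has a power set, every set is in bijection with an ordinal, and the GCH fails at some infinite cardinal that is not exceptional. If the corollary fails, then some \(V_\alpha\) satisfies \(\varphi\). By the axiom, so does a rank initial segment of \(\HOD^{L(A,\R)}\) for some universally Baire set \(A\). Any counterexample in that initial segment is a counterexample in \(\HOD^{L(A,\R)}\). But since there is a proper class of Woodin cardinals, \(L(A,\R)\) satisfies \(\AD^+ + V=L(P(\R))\) (see \cite{Woodin}). This contradicts Theorem \ref{Everywhere}.
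\end{proof}
\end{cor}

\section{Questions}
\begin{qst}
Assume \(\AD^+ + V=L(P(\R))\). Does \(\HOD\) satisfy \(2^\lambda=\lambda^+\) when \(\lambda\) is exceptional?
\end{qst}

The cofinality hypothesis in Theorem \ref{Counting}(b) serves only to show that the sequence \(\langle\nu_k\rangle_{k<\omega}\) belongs to \(\D_\theta\). Without that hypothesis, each \(\nu_k\) is still \(\theta\)-split, but we do not know how to put the whole sequence into a small model.

\begin{qst}
Can the condensation and covering theorems be used to derive square principles from \(V=\textnormal{Ultimate }L\)? For example, does the axiom imply \(\square_{\aleph_\omega}\)?
\end{qst}

\end{document}
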